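\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\C}{\mathbf C}
\renewcommand{\P}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\eps}{\varepsilon}

\title[The Cartan--Nochka theorem for moving hyperplanes]{The Cartan--Nochka theorem for moving hyperplanes with truncated counting functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
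Let $f$ be a meromorphic mapping of $\C^m$ into $\P^n(\C)$ whose rank over the field generated by $q$ moving hyperplanes in general position is $k+1$. We prove a second main theorem in which the counting functions are truncated to level $k$ and the characteristic function has the coefficient $q-2n+k-1-\eps$. The number $q-2n+k-1$ and the level $k$ are both best possible. The case $m=n=1$ is Yamanoi's theorem on small functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C^m\to\P^n(\C)$ be a meromorphic mapping whose image spans a $k$-plane. For $q$ fixed hyperplanes in general position, the theorem of Cartan \cite{Ca} and Nochka \cite{Nc} (see \cite{NW} for $m>1$) bounds $(q-2n+k-1)T_f(r)$ by the counting functions truncated to level $k$, up to $o(T_f(r))$. For moving hyperplanes and $n\ge2$, this coefficient and this level have, to our knowledge, only been obtained separately.

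After the work of Osgood \cite{Os} and Steinmetz \cite{St} on small functions, Ru and Stoll \cite{RS} reached the coefficient, up to $\eps$, without truncation; see also Shirosaki \cite{Sh}. Steinmetz's method also gives truncated inequalities, but the level then depends on $\eps$ and $q$; see \cite{DT,QC}. Level $n$ was obtained by Ru \cite{Ru}, and for degenerate mappings by Ru and Wang \cite{RW}, with a much smaller coefficient. That coefficient was raised by Thai and Quang \cite{TQ} and by Quang \cite{Q16,Q19}. We need some notation to state the last of these results.

A moving hyperplane is a meromorphic mapping $a_i:\C^m\to\P^n(\C)^*$. We fix reduced representations $f=(f_0,\dots,f_n)$ and $a_i=(a_{i0},\dots,a_{in})$ and put $(f,a_i)=\sum_la_{il}f_l$. The family $\{a_i\}_{i=1}^q$ is in general position if no determinant of $n+1$ of its members vanishes identically. Let $\cR$ be the field generated over $\C$ by the quotients $a_{il}/a_{il'}$, and let $\rank_\cR(f)$ be the dimension of the $\cR$-span of $f_0,\dots,f_n$. We write
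$$S(r)=O\Bigl(\max_{1\le i\le q}T_{a_i}(r)\Bigr)+O(1).$$
The symbol $\|$ in front of an inequality allows an exceptional set of radii of finite Lebesgue measure.

\medskip\noindent
{\bf Theorem A} (Quang \cite{Q19}). {\it Let $a_1,\dots,a_q$ be in general position, with $(f,a_i)\not\equiv0$, $\rank_\cR(f)=k+1$ and $q\ge2n-k+2$. Then}
\begin{align*}
\text{(a)}\quad&\|\ \frac{q-(n-k)}{n+2}\,T_f(r)\le\sum_{i=1}^qN^{[k]}_{(f,a_i)}(r)+o(T_f(r))+S(r),\\
\text{(b)}\quad&\|\ \frac{q-2(n-k)}{k(k+2)}\,T_f(r)\le\sum_{i=1}^qN^{[1]}_{(f,a_i)}(r)+o(T_f(r))+S(r).
\end{align*}
{\it If $q\ge(n-k+1)(k+2)$, the coefficient in {\rm(a)} may be replaced by $q/(k+2)$.}

\medskip
A weighted form of (a) is given in \cite{PNN}. For functions of one variable the problem was settled by Yamanoi.

\medskip\noindent
{\bf Theorem B} (Yamanoi \cite{Ya}). {\it Let $f$ be a nonconstant meromorphic function on $\C$, and let $a_1,\dots,a_q$ be distinct small functions with respect to $f$. For every $\eps>0$, the inequality $(q-2-\eps)T_f(r)\le\sum_iN^{[1]}_{f-a_i}(r)$ holds outside an exceptional set of radii.}

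\medskip
We extend Theorem B to all $m$, $n$ and $k$.

\begin{theorem}\label{main}
Let $f:\C^m\to\P^n(\C)$ be a meromorphic mapping. Let $a_1,\dots,a_q$ be moving hyperplanes in general position with $(f,a_i)\not\equiv0$. Suppose that $\rank_\cR(f)=k+1\ge2$ and $q\ge2n-k+2$. Then, for every $\eps>0$,
\begin{align*}
\text{\rm(a)}\quad&\|\ (q-2n+k-1-\eps)\,T_f(r)\le\sum_{i=1}^qN^{[k]}_{(f,a_i)}(r)+S(r),\\
\text{\rm(b)}\quad&\|\ \frac{q-2n+k-1-\eps}{k}\,T_f(r)\le\sum_{i=1}^qN^{[1]}_{(f,a_i)}(r)+S(r).
\end{align*}
\end{theorem}

The constants in $S(r)$ may depend on $\eps$, $f$ and the $a_i$. If $\rank_\cR(f)=1$, then $T_f(r)=S(r)$ and there is nothing to prove.

\begin{corollary}\label{cor}
Suppose in addition that $T_{a_i}(r)=o(T_f(r))$ for all $i$. Then
$$\|\ (q-2n+k-1)\,T_f(r)\le\sum_{i=1}^qN^{[k]}_{(f,a_i)}(r)+o(T_f(r)).$$
In particular, if $f$ is linearly nondegenerate over $\cR$, then Cartan's inequality holds with coefficient $q-n-1$ and level $n$.
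\end{corollary}

\noindent{\it Remarks.} 1) Put $p=q-(2n-k+2)$. The coefficients in Theorem A are $1+\frac p{n+2}$ and $\frac1k\bigl(1+\frac p{k+2}\bigr)$. Up to $\eps$, ours are $1+p$ and $\frac1k(1+p)$. Also $1+p\ge q/(k+2)$ whenever $q\ge(n-k+1)(k+2)$.

2) The number $q-2n+k-1$ in (a) is optimal for all $n,k,q$, and the level $k$ cannot be lowered when $q$ is large. The coefficient in (b) is optimal for $k=1$ and $k=n$, and its slope $1/k$ in $q$ is optimal for all $k$. Examples are given at the end of Section 4. We do not determine the best constant term in (b) for $1<k<n$.

3) For targets that are not slowly moving we do not remove $\eps$. The proof uses compactness and gives no explicit constant in $S(r)$.

\medskip
Theorem \ref{main} follows from an inequality for arbitrary moving hyperplanes. Choose coordinates with $a_{i0}\not\equiv0$ for all $i$, and put
$$g_i=\frac{(f,a_i)}{a_{i0}},\qquad\lambda_i=\log\frac{\|f\|\,\|a_i\|}{|(f,a_i)|}\ge0.$$
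Let $\nu_i$ be the divisor of $(f,a_i)$. Let $\mathcal J$ be the family of all sets $J\subset\{1,\dots,q\}$, including $\emptyset$, such that $\{g_i\}_{i\in J}$ is linearly independent over $\cR$. We denote by $\langle u\rangle_r$ the mean of $u$ over the sphere $\|z\|=r$.

\begin{theorem}\label{general}
Let $a_1,\dots,a_q$ be arbitrary moving hyperplanes with $(f,a_i)\not\equiv0$, and let $\rank_\cR(f)=k+1\ge2$. Define the divisor
$$\nu_\ram=\max_{J\in\mathcal J}\Bigl(\sum_{i\in J}\nu_i-k\,\sharp J+\binom{\sharp J}2\Bigr).$$
Then, for every $\eps>0$,
$$\|\ \Bigl\langle\max_{J\in\mathcal J}\sum_{i\in J}\lambda_i\Bigr\rangle_r+N(r,\nu_\ram)\le(k+1+\eps)T_f(r)+S(r)+O(\log r).$$
\end{theorem}

As in \cite{St}, we pass to a large space $U$ of functions in which the targets become constant subspaces. The Wronskian of $U$ only detects zeros of very high order, so we do not use it. Instead we construct a supermodular function on the subspaces of $U$ which is determined by finitely many of them, and we attach to it a potential that takes the place of the Wronskian. A maximum principle shows that this potential is almost subharmonic. At a maximum point we rescale. The limit curves then span spaces of dimension at most $k+1$, so that only Wronskians of order at most $k+1$ occur.

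Several ingredients are borrowed. Treating the targets as almost constant on small pieces is also the starting point of \cite{Ya}, although we use neither Theorem B nor covering theory. Lemma \ref{core} is the Harder--Narasimhan construction, used in Diophantine approximation in \cite{FW}; compare the treatment of Nochka weights in \cite{Vo}. The integral in Lemma \ref{layer} is the Lov\'asz extension \cite{Lo}. Rescaling at an extremal point goes back to Brody \cite{Br}, and limits of potentials were used in value distribution by Eremenko and Sodin \cite{ES}.

\section{Basic notions and auxiliary results}

\noindent{\bf (a) Nevanlinna theory.} We use the standard facts in \cite{NW}. We have $T_f(r)=\langle\log\|f\|\rangle_r-\langle\log\|f\|\rangle_1$, and counting functions are integrated from $1$ to $r$. The first main theorem reads
\begin{equation}\label{fmt}
T_f(r)=\langle\lambda_i\rangle_r+N(r,\nu_i)+S(r).
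\end{equation}
We call a function $\chi\ge0$ {\it negligible} if $\langle\chi\rangle_r=S(r)$. For example, $\bigl|\log|b|\bigr|$ is negligible for every nonzero $b\in\cR$. Spherical means and counting functions on $\C^m$ are the averages of the same quantities on the complex lines through $0$.

On $\C$ we normalize the Laplacian by $\Delta\log|z|=\delta_0$, and $D(z,t)$ denotes an open disc. For a measure $\mu$ we put
$$N(r,\mu)=\int\log^+\frac r{\max(1,|z|)}\,d\mu(z).$$
Thus $N(r,\Delta u)=\langle u\rangle_r-\langle u\rangle_1$.

\begin{lemma}[Nochka \cite{Nc}; see {\cite[\S2.4]{Fu}}]\label{nochka}
Let $1\le k\le n$ and $q>2n-k+1$. Let $v_1,\dots,v_q$ be nonzero vectors in $\C^{k+1}$, any $n+1$ of which span $\C^{k+1}$. Then there are numbers $0<\omega_i\le\tilde\omega\le1$ such that
$$\sum_{i=1}^q\omega_i=\tilde\omega(q-2n+k-1)+k+1$$
and $\sum_{i\in I}\omega_i\le\rank\{v_i\}_{i\in I}$ whenever $\sharp I\le n+1$.
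\end{lemma}

If $\sharp I\le n+1$ and $x_i\ge0$, it follows that
\begin{equation}\label{greedy}
\sum_{i\in I}\omega_ix_i\le\sum_{i\in J}x_i
\end{equation}
for some $J\subset I$ with $\{v_i\}_{i\in J}$ independent. Indeed, choose $J$ greedily in decreasing order of the $x_i$, apply the lemma to $\{i\in I:x_i>\tau\}$, and integrate over $\tau>0$.

\medskip\noindent{\bf (b) Supermodular weights.} All vector spaces in this part are complex, finite dimensional and Hermitian. A real function $\rho$ on the subspaces of such a space is {\it supermodular} if
$$\rho(X)+\rho(Y)\le\rho(X+Y)+\rho(X\cap Y).$$
If moreover $\rho\ge0$ and $\rho(0)=0$, then $\rho$ is increasing, as one sees by taking a complement.

\begin{definition}
A {\it weight} on $U$ is a pair $(\cL,\gamma)$ of the following kind. The set $\cL$ is a finite set of nonzero subspaces which contains $U$ and is closed under sums. The function $\gamma:\cL\to\Q$ is such that
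$$\rho(X)=\sum_{A\in\cL,\ A\subset X}\gamma(A)$$
is nonnegative and supermodular on the set of all subspaces $X$ of $U$.
\end{definition}

The numbers $\gamma(A)$ may be negative.

\begin{lemma}\label{weights}
Let $\mathcal A$ be a finite set of nonzero subspaces of $U$, and let $\delta>0$. There is a weight with $\mathcal A\subset\cL$ such that $\rho(X)\le\dim X$ for all $X$, and $\rho(A)\ge(1-\delta)\dim A$ for all $A\in\mathcal A$.
\end{lemma}

\begin{proof}
Let $N=\dim U$ and fix an integer $b\ge N^2/\delta$. Let $\cL_0$ consist of all sums of members of $\mathcal A\cup\{0,U\}$. Let $\cL_{t+1}$ consist of all sums of subspaces $A\cap A'$ with $A,A'\in\cL_t$. These sets are finite and increase with $t$. Denote by $X_t$ the largest member of $\cL_t$ contained in $X$, and put
$$\rho'(X)=\frac1b\sum_{t=0}^{b-1}\dim X_t-\frac N{2b}\,\dim X\,(2N-\dim X).$$
We have
$$\dim X_t+\dim Y_t=\dim(X_t+Y_t)+\dim(X_t\cap Y_t)\le\dim(X+Y)_t+\dim(X\cap Y)_{t+1}.$$
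So the first term of $\rho'$ is supermodular up to an error $N/b$. If neither of $X,Y$ contains the other, the second term satisfies the supermodular inequality with the surplus
$$\frac Nb\bigl(\dim X-\dim(X\cap Y)\bigr)\bigl(\dim Y-\dim(X\cap Y)\bigr)\ge\frac Nb.$$
For nested subspaces the inequality is trivial. Hence $\rho'$ is supermodular.

It follows that $\rho(X)=\max_{Y\subset X}\rho'(Y)$ is supermodular. It is nonnegative because $\rho'(0)=0$. The function $x(2N-x)$ increases on $[0,N]$, so $\rho'(Y)\le\rho'(Y_b)$, and therefore $\rho(X)=\rho(X_b)$. Put $\cL=\cL_b\setminus\{0\}$, and define $\gamma$ recursively by $\rho(A')=\sum_{A\subset A'}\gamma(A)$ for $A'\in\cL$. This formula then holds for every subspace in place of $A'$. Finally $\rho(X)\le\dim X$, and $\rho(A)\ge\rho'(A)\ge(1-N^2/b)\dim A$ for $A\in\mathcal A$.
\end{proof}

\begin{lemma}\label{core}
Let $\rho\ge0$ be a supermodular function on the subspaces of $V$, with finitely many values and $\rho(0)=0$. There are a finite set $\mathcal G$ of nonzero subspaces and numbers $c_G\ge0$ such that
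$$\rho(X)\le\sum_{G\in\mathcal G}c_G\dim(X\cap G)$$
for all $X$, with equality for $X=V$.
\end{lemma}

\begin{proof}
Put $G_0=0$. If $G_{l-1}\ne V$, choose $G_l\supsetneq G_{l-1}$ so as to maximize
$$\theta_l=\frac{\rho(G_l)-\rho(G_{l-1})}{\dim G_l-\dim G_{l-1}}.$$
By maximality $\theta_1\ge\theta_2\ge\dots\ge0$. For any $X$,
\begin{align*}
\rho(X\cap G_l)-\rho(X\cap G_{l-1})&\le\rho\bigl((X\cap G_l)+G_{l-1}\bigr)-\rho(G_{l-1})\\
&\le\theta_l\bigl(\dim(X\cap G_l)-\dim(X\cap G_{l-1})\bigr),
\end{align*}
with equalities for $X=V$. Sum over $l$ and take $c_{G_l}=\theta_l-\theta_{l+1}$, where the last $\theta_l$ is followed by $0$.
\end{proof}

\begin{lemma}\label{layer}
Let finitely many nonzero subspaces $A\subset V$ and real numbers $\gamma(A)$ be given, and put $\rho(X)=\sum_{A\subset X}\gamma(A)$. Let $\xi\in V^*$ vanish on none of the $A$. Put $u=\log\|\xi\|$ and $u_A=\log\|\xi|_A\|$, and let $X_\tau$ be the sum of those $A$ with $u_A\le\tau$. Then, uniformly in $\xi$,
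$$\sum_A\gamma(A)(u-u_A)=\int_{-\infty}^u\rho(X_\tau)\,d\tau+O(1).$$
\end{lemma}

\begin{proof}
There are only finitely many subfamilies. Hence every $p\in X_\tau$ is a sum of vectors of norm $O(\|p\|)$ taken from the subspaces $A$ with $u_A\le\tau$. Let $\tau_A$ be the least $\tau$ with $A\subset X_\tau$. Then $u_A-O(1)\le\tau_A\le u_A$, and the integral equals $\sum_A\gamma(A)(u-\tau_A)$.
\end{proof}

\noindent{\bf (c) Sequences of holomorphic maps.} A sequence of maps is said to be defined {\it on} a plane domain $\Omega$ if every compact subset of $\Omega$ lies in the domain of all but finitely many of them.

\begin{lemma}\label{normal}
Let $F_j\not\equiv0$ be a sequence of holomorphic maps on $\Omega$ into a fixed finite dimensional space. Suppose that the measures $\Delta\log\|F_j\|$ are locally uniformly bounded. After passing to a subsequence, there is a holomorphic map $F\not\equiv0$ on $\Omega$ such that, near each point, $e_jF_j\to F$ uniformly for some zero-free holomorphic functions $e_j$. Moreover $\Delta\log\|F_j\|\to\Delta\log\|F\|$ weakly. If $\Omega=\C$ and the limit measure has finite mass, then $F$ may be taken to be a polynomial map, and the mass is its degree.
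\end{lemma}

We call $F$ a {\it normalized limit} of the sequence.

\begin{proof}
On a disc $D\Subset\Omega$ write $\log\|F_j\|=\operatorname{Re}h_j+\pi_j$, where $h_j$ is holomorphic and $\pi_j\le0$ is a Green potential. The $\pi_j$ are bounded in $L^1(D)$. So $e^{-h_j}F_j$ is bounded and no subsequence tends to zero. Use Montel's theorem and a diagonal argument over a countable cover by discs. By the maximum principle, applied to the quotients of the multipliers and to their inverses, the local limits differ on overlaps by zero-free factors. Line bundles on $\Omega$ are trivial, so after multiplication by zero-free functions the local limits patch to a map $F$. The measures converge because $\log\|e_jF_j\|\to\log\|F\|$ in $L^1_{\rm loc}$. Finally, a subharmonic function on $\C$ of finite mass is the sum of a harmonic function and a function bounded above by $O(\log(2+|z|))$. This gives the last assertion.
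\end{proof}

\begin{lemma}\label{integer}
Let $F_j\not\equiv0$ be holomorphic maps of a neighbourhood of $\{|z|\le2\}$ into Hilbert spaces, which may depend on $j$. Put $\mu_j=\Delta\log\|F_j\|$. If $\mu_j(\{\frac12<|z|<2\})\to0$, then the distance from $\mu_j(D(0,1))$ to $\Z$ tends to zero.
\end{lemma}

\begin{proof}
On the annulus write $\log\|F_j\|=\alpha_j\log|z|+\operatorname{Re}h_j+\pi_j$, where $h_j$ is holomorphic and $\pi_j\le0$ is the Green potential. The circular mean of $\pi_j$ is a convex function of $\log|z|$. It vanishes at both ends, and its slope tends to zero uniformly. Hence $\alpha_j-\mu_j(D(0,1))\to0$, and $\pi_j(z_j)\to0$ for some points with $|z_j|=1$.

Let $n_j$ be an integer nearest to $\alpha_j$. Let $\varphi_j$ be the inner product of $z^{-n_j}e^{-h_j}F_j$ with the unit vector $F_j(z_j)/\|F_j(z_j)\|$. Then $|\varphi_j|\le|z|^{\alpha_j-n_j}$ and $|\varphi_j(z_j)|\to1$. If $\beta$ is a limit point of $\alpha_j-n_j$, we obtain a holomorphic function $\varphi$ on the annulus with $|\varphi|\le|z|^\beta$ and equality at an interior point. Thus $|\varphi|\equiv|z|^\beta$. This forces $\beta\in\Z$, so $\beta=0$.
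\end{proof}

\section{A second main theorem for weighted subspaces}

In this section we fix an integer $k\ge1$, a space $U$ with a weight $(\cL,\gamma)$, and a function $\rk:\cL\to\{1,\dots,k+1\}$ such that
\begin{equation}\label{rank}
\rk A\le\rk(A+A')\le\rk A+\rk A',\qquad\rho(A)\le\rk A\qquad(A,A'\in\cL).
\end{equation}
The letter $A$ always denotes a member of $\cL$. We put $L(x)=kx-\binom x2$.

A {\it framed curve} on a plane domain consists of holomorphic maps $\Phi$ into $U^*$ and $\Xi_A$ into $\bigwedge^{\rk A}A^*$ such that, with $\Phi_A=\Phi|_A$,
$$\Phi_A\not\equiv0,\qquad\Xi_A\not\equiv0,\qquad\Phi_A\wedge\Xi_A\equiv0\qquad(A\in\cL).$$
We also regard $\Phi$ as a linear map from $U$ to holomorphic functions. Put $\mu_A=\Delta\log\|\Phi_A\|$, and let $\nu_A(z)=\mu_A(\{z\})$ be the order of $\Phi_A$ at $z$. For a family of integers $\mathbf n=(n_A)$ define
$$\mathcal Z(\mathbf n)=\max\Bigl\{0,\ \max_{X\in\cL}\Bigl(\sum_{A\subset X}\gamma(A)n_A-L(\rk X)\Bigr)\Bigr\}.$$
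Let $Z$ be the discrete measure with mass $\mathcal Z((\nu_A(z))_A)$ at $z$. If $F^l$ is the space of all $p\in U$ such that $\Phi(p)$ vanishes at $z$ to order at least $l$, then
\begin{equation}\label{orders}
\sum_{A\subset X}\gamma(A)\nu_A(z)=\sum_{l\ge1}\rho(X\cap F^l).
\end{equation}
Since $\rho$ is increasing, this gives
\begin{equation}\label{Zbound}
0\le Z(\{z\})\le\sum_A\gamma(A)\nu_A(z).
\end{equation}

\begin{proposition}\label{key}
For every $\eps>0$ there is a constant $C$ with the following property. Given a framed curve on $\C$, put $\mu_\Xi=\sum_A\Delta\log\|\Xi_A\|$ and $\mu_1=\mu_\Xi+\sum_A\mu_A$. Then, for all $r\ge2$,
\begin{align*}
N(r,Z)\le{}&\sum_A\bigl(\gamma(A)+\eps\bigr)N(r,\mu_A)\\
&+C\Bigl(N(r,\mu_\Xi)+\log r+\log^+\mu_1\bigl(\overline D(0,r)\bigr)+\mu_1\bigl(\overline D(0,2)\bigr)\Bigr).
\end{align*}
\end{proposition}

The constant $C$ does not depend on the curve. The proof occupies the rest of the section.

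\medskip\noindent{\bf (a) Limits of framed curves.} A sequence of framed curves $(\Phi^j,\Xi^j_A)$ on $\Omega$ is {\it tame} if the measures $\mu_A^j$ are locally uniformly bounded and $\Delta\log\|\Xi_A^j\|\to0$ weakly, for all $A$. By Lemma \ref{normal} and \eqref{Zbound}, we may pass to a subsequence for which all $\Phi^j_A$ and $\Xi^j_A$ have normalized limits and
$$\mu_A^j\to\bar\mu_A,\qquad Z^j\to\bar Z$$
weakly. We then call the sequence {\it convergent}. The atoms of $\bar\mu_A$ are integers, and $\bar Z$ is carried by the discrete set of these atoms.

Fix a convergent tame sequence and $Y\in\cL$, and put $y=\rk Y$. Let $Y_1=Y$. If $Y_i\ne0$, let $P_i$ be a normalized limit of $\Phi^j_{Y_i}$, regarded as a linear map $Y_i\to\mathcal O(\Omega)$. Let $Y_{i+1}\subsetneq Y_i$ be the largest member of $\cL\cup\{0\}$ contained in $\ker P_i$. We say that $A\subset Y$ has {\it level} $i$ if $A\subset Y_i$ and $A\not\subset Y_{i+1}$. In that case $P_i|_A$ is a normalized limit of $\Phi^j_A$. So $\bar u_A=\log\|P_i|_A\|$ satisfies $\Delta\bar u_A=\bar\mu_A$.

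The logarithm of the norm of a normalized limit of $\Xi^j_A$ is harmonic. That limit is therefore a zero-free function times a constant vector $\Xi\ne0$. For $A\subset Y_i$ we have $P_i|_A\wedge\Xi=0$, and the space $\{\xi\in A^*:\xi\wedge\Xi=0\}$ has dimension at most $\rk A$. Hence
\begin{equation}\label{dim}
\dim P_i(A)\le\rk A\qquad(A\subset Y_i).
\end{equation}

On the subspaces $G$ of $P_i(Y_i)$, the function $\rho(P_i^{-1}G)-\rho(Y_{i+1})$ is nonnegative and supermodular, and it vanishes at $0$. Let $\mathcal G_i$ and $c_G$ be given by Lemma \ref{core} for this function. For every subspace $X\subset Y_i$ we have $\rho(X)-\rho(X\cap Y_{i+1})\le\rho(X+Y_{i+1})-\rho(Y_{i+1})$. Therefore
\begin{equation}\label{star}
\sum_{\substack{A\subset X\\A\text{ of level }i}}\gamma(A)=\rho(X)-\rho(X\cap Y_{i+1})\le\sum_{G\in\mathcal G_i}c_G\dim\bigl(G\cap P_i(X)\bigr),
\end{equation}
with equality for $X=Y_i$.

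Fix a Hermitian norm on each $P_i(Y_i)$. Let $d_G=\dim G$, and let $W(G)$ be the Wronskian of an orthonormal basis of $G$. Summing over all $i$ and all $G\in\mathcal G_i$, we define
$$\cW=\sum_Gc_G\log|W(G)|,\qquad\kappa=\sum_Gc_G\binom{d_G}2.$$
We have $d_G\le y$ by \eqref{dim}, and $\sum_Gc_Gd_G=\rho(Y)\le y$. Hence
\begin{equation}\label{kappa}
0\le\kappa\le\binom y2\le L(y).
\end{equation}
Finally, writing $i(A)$ for the level of $A$, put
$$w=\sum_{A\subset Y}\gamma(A)\bar u_A,\qquad h=\sum_{A\subset Y}\bigl(\bar u_{Y_{i(A)}}-\bar u_A\bigr)\ge0.$$

\begin{lemma}\label{wronskian}
{\rm(i)} Let $b\in\Omega$ and $n_A=\bar\mu_A(\{b\})$. If $X\in\cL$, $X\subset Y$ and $x=\rk X$, then
$$\Delta\cW(\{b\})\ge\sum_{A\subset X}\gamma(A)n_A-L(x)+\frac xy\bigl(L(y)-\kappa\bigr).$$

{\rm(ii)} If $\Omega=\C$ and all $\bar\mu_A$ have finite mass, then
$$\Delta\cW(\C)\le\sum_{A\subset Y}\gamma(A)\bar\mu_A(\C)-\kappa.$$

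{\rm(iii)} Let $M>0$. Suppose that $D(z,t)\subset\Omega$ and $\bar\mu_A(D(z,t))\le M$ for all $A$. Denote means over $D(z,t/2)$ by a star. Then
$$\cW^*\le w^*+\kappa\log\frac{1+h^*}t+C,$$
where $C$ does not depend on $z$ and $t$.
\end{lemma}

\begin{proof}
(i) Put $\alpha=(y-x)/2$ and $\beta(d)=\sum_{l=d-x}^{d-1}(l-\alpha)^+$. We first check that
\begin{equation}\label{beta}
\beta(d)\le\frac xy\binom d2\qquad(0\le d\le y).
\end{equation}
Equality holds for $d=0$ and $d=y$. From $d$ to $d+1$, the left side grows by $\min\{x,(d-\alpha)^+\}$ and the right side by $xd/y$. The first increment is at most the second for $d\le y/2$, and at least the second for $y/2\le d\le y$. This proves \eqref{beta}.

For $\tau\ge0$ let $\theta(\tau)$ be the sum of the $\gamma(A)$ with $A\subset X$ and $n_A>\tau$. Let $X_{i,\tau}$ be the largest member of $\cL\cup\{0\}$ in $X\cap Y_i$ on which $P_i$ vanishes at $b$ to order greater than $\tau$. It contains every $A\subset X\cap Y_{i+1}$. Hence
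$$\theta(\tau)=\sum_i\bigl(\rho(X_{i,\tau})-\rho(X_{i,\tau}\cap Y_{i+1})\bigr)\le\sum_i\bigl(\rho(X\cap Y_i)-\rho(X\cap Y_{i+1})\bigr)\le x.$$
Let $o_0<\dots<o_{d_G-1}$ be the orders at $b$ of the nonzero elements of $G$. Then $o_l\ge l$, and $W(G)$ has order $\sum_l(o_l-l)$ at $b$. By \eqref{dim} we have $\dim P_i(X_{i,\tau})\le x$, so \eqref{star} gives
$$\theta(\tau)\le\sum_Gc_G\min\bigl\{x,\ \sharp\{l:o_l>\tau\}\bigr\}.$$
Use the first bound for $\tau<\alpha$ and the second for $\tau\ge\alpha$. Since $(o_l-\alpha)^+\le(o_l-l)+(l-\alpha)^+$, we obtain from \eqref{beta}
\begin{align*}
\sum_{A\subset X}\gamma(A)n_A=\int_0^\infty\theta(\tau)\,d\tau
&\le\alpha x+\sum_Gc_G\sum_{l\ge d_G-x}(o_l-\alpha)^+\\
&\le\alpha x+\Delta\cW(\{b\})+\frac xy\kappa.
\end{align*}
It remains to note that $\alpha x=L(x)-\frac xyL(y)$.

(ii) We may take the $P_i$ to be polynomial. Then $\bar\mu_A(\C)$ is the degree of $P_{i(A)}|_A$. Let $m_0<\dots<m_{d_G-1}$ be the degrees of the nonzero elements of $G$, so that $\deg W(G)=\sum_lm_l-\binom{d_G}2$. Apply \eqref{star} to $X=\{p\in Y_i:\deg P_i(p)\le d\}$, and sum over $i$ and over $0\le d<N$, with $N$ large. This gives
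$$\sum_{A\subset Y}\gamma(A)\bigl(N-\bar\mu_A(\C)\bigr)\le\sum_Gc_G\sum_l(N-m_l).$$
The terms containing $N$ cancel, and (ii) follows.

(iii) We treat one level $i$ at a time, so let $A$ have level $i$. On $D(z,t)$ write $\bar u_A=H_A+\pi_A$, where $H_A$ is the least harmonic majorant and $\pi_A\le0$ is the Green potential. Put $E=-\sum_A\pi_A$. The mass bound gives $E^*\le C$.

By the equality case of \eqref{star}, multiplying $P_i$ by a zero-free function changes neither $\cW-w$ nor $h$. We may thus assume that $H_{Y_i}=0$. Then $H_A\le0$ and $|H_A(z)|\le h^*+C$. Harnack's inequality gives $|\nabla H_A|\le C(1+h^*)/t$ on $D(z,3t/4)$. Put $t'=t/(4(1+h^*))$. For $\zeta\in D(z,t/2)$ we then have $\bar u_A\le H_A(\zeta)+C$ on $D(\zeta,t')$. By Cauchy's estimates,
$$|P_i(p)^{(l)}(\zeta)|\le C\,t'^{-l}e^{\bar u_A(\zeta)+E(\zeta)}\|p\|\qquad(p\in A,\ 0\le l\le k).$$

Suppose that no $P_i|_A$ vanishes at $\zeta$. Let $u$ and $X_\tau$ be as in Lemma \ref{layer}, for the subspaces of level $i$ and the functional $p\mapsto P_i(p)(\zeta)$ on $Y_i$. Only finitely many subspaces can occur as $X_\tau$. So every unit vector $g\in P_i(X_\tau)$ satisfies $|g^{(l)}(\zeta)|\le C\,t'^{-l}e^{\tau+E(\zeta)}$. Compute $|W(G)|$ in an orthonormal basis adapted to the filtration $G\cap P_i(X_\tau)$. We get
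$$\log|W(G)(\zeta)|\le d_Gu-\int_{-\infty}^u\dim\bigl(G\cap P_i(X_\tau)\bigr)\,d\tau-\binom{d_G}2\log t'+C(1+E(\zeta)).$$
Multiply by $c_G$ and sum over $G\in\mathcal G_i$. By \eqref{star} and Lemma \ref{layer}, the first two terms on the right contribute at most $\sum_A\gamma(A)\bar u_A(\zeta)+C$. Averaging over $\zeta$ and summing over $i$ gives (iii).
\end{proof}

\noindent{\bf (b) Clusters of zeros.} Several atoms of $Z^j$ may tend to the same point. The next lemma shows that the Wronskians of the limit still account for all of them.

\begin{lemma}\label{cluster}
For a convergent tame sequence and $b\in\Omega$, we have $\bar Z(\{b\})\le\mathcal Z(\mathbf n)$, where $n_A=\bar\mu_A(\{b\})$. Consequently $\bar Z\le\Delta\cW$, where $\cW$ is formed with $Y=U$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by Lemma \ref{wronskian}(i) and \eqref{kappa}. We prove the first, for all sequences and points, by induction on the integer $|\mathbf n|=\sum_An_A$. If $|\mathbf n|=0$, then $\bar Z(\{b\})=0$.

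Let $|\mathbf n|\ge1$, and put $\hat\mu^j=\sum_A\mu_A^j$. Choose a closed disc $D_0$ centred at $b$ with $\sum_A\bar\mu_A(D_0)<|\mathbf n|+\frac14$. For large $j$, let $\overline D(b_j,r_j)\subset D_0$ be a closed disc of least radius whose $\hat\mu^j$-mass is at least $|\mathbf n|-\frac12$. Then $r_j\to0$ and $b_j\to b$. The rest of $D_0$ has mass less than $1$, so it contains no zero of any $\Phi_A^j$. Hence
$$Z^j\bigl(\overline D(b_j,r_j)\bigr)\to\bar Z(\{b\}).$$
Suppose that $r_j=0$ for infinitely many $j$. For large such $j$ the integers $\nu^j_A(b_j)$ are at most $n_A$ and have sum at least $|\mathbf n|-\frac12$. So they equal $n_A$, and we are done.

Otherwise use the coordinate $(z-b_j)/r_j$. This gives a tame sequence on $\C$, which we may assume convergent, with limits $\mu_A'$ and $Z'$. We have $\mu_A'(\C)\le n_A$ and $\sum_A\mu_A'(\C)\ge|\mathbf n|-\frac12$. These masses are integers by Lemma \ref{normal}, so $\mu'_A(\C)=n_A$ for all $A$. By the minimality of $r_j$, no point has mass $|\mathbf n|$ for $\sum_A\mu'_A$. Also $\bar Z(\{b\})\le Z'(\C)$.

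We may assume that $Z'\ne0$. Let $\zeta_1,\dots,\zeta_s$ be its atoms. By induction there are $X_l\in\cL$, with $x_l=\rk X_l$, such that
$$Z'(\{\zeta_l\})\le\sum_{A\subset X_l}\gamma(A)\mu_A'(\{\zeta_l\})-L(x_l).$$
Apply Lemma \ref{wronskian} to the rescaled sequence, with $Y=X_1+\dots+X_s$. By \eqref{rank} we have $\sum_lx_l\ge y$. So parts (ii) and (i), together with \eqref{kappa}, give
$$\sum_{A\subset Y}\gamma(A)n_A-\kappa\ge\sum_l\Delta\cW(\{\zeta_l\})\ge Z'(\C)+L(y)-\kappa.$$
Thus $\bar Z(\{b\})\le Z'(\C)\le\mathcal Z(\mathbf n)$.
\end{proof}

\noindent{\bf (c) The maximum principle.} In Proposition \ref{key} we may assume that $\eps$ is rational. Fix an {\it irrational} number $K>\binom{k+1}2$ and a number $M>\max\{2,2K/\eps\}$. Let $B\ge36M$ be an integer and let $0<\eta<\frac12$. For a framed curve on $\C$, define on $D(0,1+\eta)$ the measures
\begin{gather*}
\mu_0=\sum_A\mu_A+B\mu_\Xi,\qquad\mu_{\rm hyp}=-\frac B2\Delta\log\bigl((1+\eta)^2-|z|^2\bigr),\\
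\mu=\mu_0+\mu_{\rm hyp},\qquad\sigma=\sum_A\gamma(A)\mu_A-Z+\eps\mu.
\end{gather*}
By \eqref{Zbound}, we have $|\sigma|\le C\mu$ and $\sigma\ge-C\mu_0$, with $C$ independent of $B$, $\eta$ and the curve. Let
$$v(z)=-\int_{|\zeta|<1}\log\Bigl|\frac{1-\bar\zeta z}{z-\zeta}\Bigr|\,d\sigma(\zeta),$$
so that $\Delta v=\sigma$ on the unit disc. For $|z|\le1-\eta$ put
$$t(z)=\sup\{t\ge0:\mu(D(z,t))<M\}.$$
This function is $1$-Lipschitz, and $\mu(D(z,t(z)))\le M\le\mu(\overline D(z,t(z)))$. The density of $\mu_{\rm hyp}$ lies between $\frac B{4\pi}(1+\eta-|z|)^{-2}$ and $\frac B\pi(1+\eta-|z|)^{-2}$. It follows that
\begin{equation}\label{small}
t(z)\le3\sqrt{M/B}\,(1+\eta-|z|)\le6\sqrt{M/B}\,(1-|z|)\le1-|z|.
\end{equation}
Where $t(z)>0$, let $v^*(z)$ be the mean of $v$ over $D(z,t(z)/2)$, and put
$$\Psi(z)=v^*(z)-K\log t(z).$$
The zeros of $t$ are the finitely many atoms $b$ of $\mu$ of mass at least $M$. Near such a point $t(z)=|z-b|$, and $\sigma(\{b\})\ge\eps M>K$ by \eqref{Zbound}. So $\Psi\to-\infty$ at $b$. Elsewhere $\Psi$ is continuous. Hence $\Psi$ attains a maximum on $\{|z|\le1-\eta\}$.

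\begin{lemma}\label{max}
There is an integer $B\ge36M$ such that, for every framed curve on $\C$ and every $\eta$, no maximum point of $\Psi$ lies in $\{|z|\le1-2\eta\}$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $B_j\to\infty$ and maximum points $z_j$. The disc of radius $(1-|z_j|)/2$ about $z_j$ lies in the set over which the maximum is taken. Use the coordinate $(z-z_j)/t(z_j)$ and add a constant to $v$. By \eqref{small} we obtain $\mu^j,\sigma^j,v_j,t_j$ on discs exhausting $\C$, with
\begin{equation}\label{vj}
t_j(0)=1,\qquad v_j^*(0)=0,\qquad v_j^*\le K\log t_j\quad\text{where }t_j>0.
\end{equation}

{\it Step 1: passage to the limit.} We may assume that $t_j\to\bar t$ locally uniformly on $\C$. Let $\Omega$ be the component of $\{\bar t>0\}$ containing $0$. It contains $D(z,\bar t(z))$ for each $z\in\Omega$. The $\mu^j$ are locally uniformly bounded on $\Omega$. So we may assume that $\mu^j\to\bar\mu$ weakly there, and then $\bar\mu(D(z,\bar t(z)))\le M$. Since $\mu_\Xi^j\le\mu^j/B_j$, the framed curves form a tame sequence on $\Omega$. We may assume that it is convergent. Note that $\sum_A\bar\mu_A\le\bar\mu$.

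A subsequence of $v_j$ converges in $L^1_{\rm loc}(\Omega)$. To see this, let $\Omega'\Subset\Omega$ be a domain containing $0$. Let $\Omega''\Subset\Omega$ be an open set containing the discs $D(z,\frac34\bar t(z))$ for $z\in\Omega'$. On $\Omega''$, the function $v_j$ is the sum of a harmonic function $H_j$ and the logarithmic potential of $\sigma^j|_{\Omega''}$. These potentials are relatively compact in $L^1(\Omega'')$. Their means over $D(z,t_j(z)/2)$, for $z\in\Omega'$, are uniformly bounded. By \eqref{vj}, the $H_j$ are uniformly bounded above on $\Omega'$ and bounded at $0$. Harnack's theorem and a diagonal argument now give a limit $\bar v$. It satisfies
$$\Delta\bar v=\sum_A\gamma(A)\bar\mu_A-\bar Z+\eps\bar\mu,\qquad\bar v^*\le K\log\bar t,$$
where the star now denotes the mean over $D(z,\bar t(z)/2)$.

{\it Step 2: a subharmonic function.} Form $\cW,w,h,\kappa$ with $Y=U$. Put $\eps'=\eps/(2\,\sharp\cL)$ and
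$$\psi=\bar v+\cW-w-\eps'h.$$
We have $\Delta h\le\sharp\cL\cdot\bar\mu$. By Lemma \ref{cluster},
$$\Delta\psi=(\Delta\cW-\bar Z)+\eps\bar\mu-\eps'\Delta h\ge\frac\eps2\bar\mu.$$
So $\psi$ may be taken to be subharmonic on $\Omega$. Since $\kappa\log(1+x)-\eps'x$ is bounded above for $x\ge0$, Lemma \ref{wronskian}(iii) yields
\begin{equation}\label{psi}
\psi\le\psi^*\le(K-\kappa)\log\bar t+C.
\end{equation}
Here $0<K-\kappa\le K$ by \eqref{kappa}.

{\it Step 3: the case $\Omega=\C$.} We have $\bar t(z)\le1+|z|$, so \eqref{psi} shows that $\Delta\psi(\C)\le K$. But $\bar\mu(\overline D(0,1))\ge M$, so $\Delta\psi(\C)\ge\eps M/2>K$. This is a contradiction.

{\it Step 4: the case $\Omega\ne\C$.} Let $b\in\partial\Omega$. The function $\bar t$ vanishes on $\partial\Omega$, and hence $\bar t(z)\le|z-b|$. By \eqref{psi}, $\psi$ extends to a subharmonic function on $\C$ which is $-\infty$ outside $\Omega$. The function $\psi-(K-\kappa)\log|z-b|$ is subharmonic and bounded above on $\C\setminus\{b\}$, so it is constant. Therefore $\Omega=\C\setminus\{b\}$ and $\bar\mu=0$ on $\Omega$.

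Now $\bar v$ is harmonic on $\Omega$, and $\bar v=\bar v^*\le K\log|z-b|$. So $\bar v-K\log|z-b|$ is constant. Test $\Delta v_j=\sigma^j$ against a cutoff function equal to $1$ near $b$. Since $|\sigma^j|\to0$ on compact subsets of $\Omega$, we find that
$$\sigma^j(D(b,1))\to K.$$

On the other hand, $\mu^j$ is the sum of the $\mu_A^j$ and of one more measure of the form $\Delta\log\|F_j\|$. In the original coordinate, $F_j$ is the $B_j$-th tensor power of the tensor product of all $\Xi_A^j$ and of the $\ell^2$-valued map $\bigl(z^l/(1+\eta_j)^{l+1}\bigr)_{l\ge0}$. By Lemma \ref{integer}, each of these measures gives $D(b,1)$ a mass within $o(1)$ of an integer. Let $Q$ be a common denominator of $\eps$ and all $\gamma(A)$. The atoms of $Z^j$ lie in $\frac1Q\Z$. Hence $\sigma^j(D(b,1))$ is within $o(1)$ of $\frac1Q\Z$. This contradicts the irrationality of $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
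Fix $B$ as in Lemma \ref{max}. From now on constants may depend on $B$. Let $n_0$ be the least integer with $n_0\ge\mu_0(\overline D(0,r))+10$. One of the $n_0$ annuli
$$r\Bigl(1-\frac{l+1}{n_0^2}\Bigr)<|z|<r\Bigl(1-\frac l{n_0^2}\Bigr),\qquad0\le l<n_0,$$
has $\mu_0$-mass at most $1$. Let $r'$ be its outer radius. Replacing $r$ by $r'$ changes $N(r,Z)$, $N(r,\mu_A)$ and $N(r,\mu_\Xi)$ by $O(1)$.

Use the coordinate $z/r'$, and put $\tau=1/r'$ and $\eta=n_0^{-3}$. The annulus $\mathcal N=\{1-n_0^{-2}<|z|<1\}$ now has $\mu_0$-mass at most $1$. Let $z_0$ be a maximum point of $\Psi$. By Lemma \ref{max}, $1-2\eta<|z_0|\le1-\eta$. Hence $D(z_0,\eta)\subset\mathcal N$, and $\mu(D(z_0,t))\le1+Bt^2/\eta^2$ for $t\le\eta$. This shows that $t(z_0)\ge\eta/\sqrt B$.

We estimate $v^*(z_0)$ using $\sigma\ge-C\mu_0$. If $\zeta\in\mathcal N$, the mean of the Green function with pole $\zeta$ over $D(z_0,t(z_0)/2)$ is at most $C\log n_0$. If $|\zeta|\le1-n_0^{-2}$ and $z$ lies in that disc, then
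$$\log\Bigl|\frac{1-\bar\zeta z}{z-\zeta}\Bigr|\le\frac{1-|z|^2}{|z-\zeta|}\le\frac C{n_0}.$$
The total mass of $\mu_0$ in the unit disc is at most $n_0$. Thus $\Psi(z_0)\le C\log n_0$. Since $t\le1$, it follows that $v^*(z)\le C\log n_0$ wherever $v^*$ is defined.

At such points we also have
$$v(z)-v^*(z)\le C\int\log^+\frac{t(z)}{|z-\zeta|}\,d\mu_0(\zeta)\le CM\log\frac1\tau+C\int\log^+\frac\tau{|z-\zeta|}\,d\mu_0(\zeta).$$
Averaging over $|z|=\tau$, we obtain
$$-\int_{|\zeta|<1}\log\frac1{\max(\tau,|\zeta|)}\,d\sigma(\zeta)=\langle v\rangle_\tau\le C\bigl(\log n_0+\log r+\mu_0(D(0,2\tau))\bigr).$$
The integral of the same kernel against $\mu_{\rm hyp}$ is at most $\frac B2\log\frac{(1+\eta)^2}{(1+\eta)^2-1}\le C\log n_0$. Return to the original coordinate and use $\mu_0\le B\mu_1$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{general}}

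\begin{proof}[Proof of Theorem \ref{general}]
Fix $0<\delta<\frac12$.

{\it Step 1: the framed curve.} After renumbering, assume that $f_0,\dots,f_k$ form a basis of the $\cR$-span of $f_0,\dots,f_n$. Write $g_i=\sum_{l=0}^kb_{il}f_l$ with $b_{il}\in\cR$. Let $V(d)$ be the $\C$-span of the monomials of degree at most $d$ in the $b_{il}$. Its dimension grows polynomially in $d$. So we can fix $d$ with $\dim V(d)\ge(1-\delta)s$, where $s=\dim V(d+1)$. Put
$$U=\bigoplus_{l=0}^kV(d+1)f_l,\qquad A_J=\bigoplus_{i\in J}V(d)g_i\subset U\quad(J\in\mathcal J),$$
and fix a Hermitian norm on $U$.

For a subspace $A\subset U$, let $\rk A$ be the dimension of its $\cR$-span. That span projects injectively onto some $\rk A$ of the coordinates with respect to $f_0,\dots,f_k$. Hence $\dim A\le s\rk A$. Apply Lemma \ref{weights} to the nonzero $A_J$, and divide the resulting weight by $s$. Then \eqref{rank} holds, and
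\begin{equation}\label{AJ}
\rk A_J=\sharp J,\qquad\rho(A_J)\ge(1-2\delta)\,\sharp J\qquad(J\in\mathcal J).
\end{equation}

Choose an entire function $\varphi\not\equiv0$ with $N_\varphi(r)=S(r)$ such that $\varphi V(d+1)$ and all $\varphi V(d)/a_{i0}$ consist of entire functions. A product of the $a_{i0}$ and of powers of the denominators of the $b_{il}$ will do. Define $\Phi(p)=\varphi p$ for $p\in U$. Then $\Phi=\sum_{l=0}^kf_l\beta_l$, where $\beta_l(p)$ is $\varphi$ times the $l$-th coordinate of $p$. Each $\beta_l$ is a holomorphic map $\C^m\to U^*$.

For $A\in\cL$, the family $\{\beta_l|_A\}_l$ has generic rank $\rk A$. Let $\Xi_A$ be the exterior product of a maximal generically independent subfamily. Then $\Xi_A\not\equiv0$, $\Phi_A\not\equiv0$ and $\Phi_A\wedge\Xi_A\equiv0$. With $u_A=\log\|\Phi_A\|$, we have
\begin{equation}\label{growth}
\langle\log\|\Xi_A\|\rangle_r=S(r),\qquad\langle u_A\rangle_r\le T_f(r)+S(r).
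\end{equation}
Put $w=\sum_A\gamma(A)u_A$.

{\it Step 2: multiplicities.} On almost every line $\ell$ through $0$ we obtain a framed curve, and $(f,a_i)|_\ell\not\equiv0$. Let $\nu_{i,\ell}$ be the divisor of $(f,a_i)|_\ell$, and define $\nu_{\ram,\ell}$ from these divisors by the formula for $\nu_\ram$. Every function in $\Phi(A_{\{i\}})$ is an entire multiple of $(f,a_i)$. Hence, for $z\in\ell$ and $J\in\mathcal J$, the space $A_J\cap F^l$ in \eqref{orders} contains $A_{J'}$, where $J'=\{i\in J:\nu_{i,\ell}(z)\ge l\}$. By \eqref{orders} and \eqref{AJ},
$$Z\ge\nu_{\ram,\ell}-2\delta\sum_i\nu_{i,\ell}.$$

Apply Proposition \ref{key} with $\eps=\delta/\sharp\cL$, and average over $\ell$. Away from the origin, almost every line meets the support of $\sum_i\nu_i$ transversally at regular points. So the average of $N(r,\nu_{\ram,\ell})$ is $N(r,\nu_\ram)+O(\log r)$. The average of $N(r,\mu_A)$ is $\langle u_A\rangle_r+O(1)$, and that of $N(r,\mu_\Xi)$ is $S(r)$.

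Let $\Theta(r)$ be the average of $N(r,\mu_1)$. It is increasing, and $\Theta(r)=O(T_f(r))+S(r)$ by \eqref{growth}. The average of $\mu_1(\overline D(0,r))$ is finite for all $r$ and equals $r\Theta'(r)$ for almost all $r$. Since $\int\Theta'(1+\Theta)^{-2}dr<\infty$, we have $\|\ \Theta'\le(1+\Theta)^2$. By concavity of the logarithm, the average of $\log^+\mu_1(\overline D(0,r))$ is therefore $O(\log r+\log(1+\Theta(r)))$ outside a set of finite measure. Using \eqref{fmt} and \eqref{growth}, we conclude that
\begin{equation}\label{count}
\|\ N(r,\nu_\ram)\le\langle w\rangle_r+(2q+2)\delta\,T_f(r)+S(r)+O(\log r).
\end{equation}

{\it Step 3: proximity.} Apply Lemma \ref{layer} to $\xi=\Phi(z)$, at a point where no $\Phi_A$ vanishes. For $J\in\mathcal J$, the space $X_\tau$ contains $A_{J'}$, where $J'=\{i\in J:u_{A_{\{i\}}}(z)\le\tau\}$. So \eqref{AJ} gives
$$\rho(U)u_U-w\ge(1-2\delta)\sum_{i\in J}\bigl(u_U-u_{A_{\{i\}}}\bigr)-O(1).$$
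The space $U$ contains $f_0,\dots,f_k$, and the other $f_l$ are $\cR$-linear combinations of these. Hence $u_U\ge\log(|\varphi|\,\|f\|)-\chi$ with $\chi$ negligible. Likewise $u_{A_{\{i\}}}\le\log|\varphi g_i|+\chi$. After enlarging $\chi$, we get $u_U-u_{A_{\{i\}}}\ge\lambda_i-\chi$. Since $\rho(U)\le k+1$ and $\langle\lambda_i\rangle_r\le T_f(r)+S(r)$, it follows that
$$\Bigl\langle\max_{J\in\mathcal J}\sum_{i\in J}\lambda_i\Bigr\rangle_r+\langle w\rangle_r\le(k+1+2q\delta)T_f(r)+S(r).$$
Add \eqref{count} and choose $\delta$ with $(4q+2)\delta\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If all $a_i$ are constant, (a) is the Cartan--Nochka theorem recalled in the introduction. Otherwise $\log r=S(r)$, which we now assume.

By general position, any $n+1$ of the $g_i$ span the $\cR$-span of $f_0,\dots,f_n$. Evaluate the matrix $(b_{il})$ at a point where all its nonzero minors are finite and nonzero. Its rows become vectors in $\C^{k+1}$ with the same rank function as the $g_i$. Let $\omega_i$ and $\tilde\omega$ be given by Lemma \ref{nochka} for these vectors.

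For $\sharp I=n+1$ put $D_I=\det(a_i)_{i\in I}$. Cramer's rule gives
$$\min_{i\in I}\lambda_i\le\log\frac{\prod_{i\in I}\|a_i\|}{|D_I|}+O(1),$$
and the right side is bounded by a negligible function. It also gives $\min_{i\in I}\nu_i\le\nu_{D_I}$ as divisors, and $N_{D_I}(r)=S(r)$. At each point apply \eqref{greedy} to the $n+1$ largest of the numbers $\lambda_i$. Do the same with the numbers $(\nu_i-k)^+$. We obtain
$$\sum_i\omega_i\lambda_i\le\max_{J\in\mathcal J}\sum_{i\in J}\lambda_i+\chi,\qquad\sum_i\omega_i(\nu_i-k)^+\le\nu_\ram+q\sum_I\nu_{D_I},$$
with $\chi$ negligible. Now \eqref{fmt} and Theorem \ref{general}, applied with $\tilde\omega\eps$ in place of $\eps$, give
$$\|\ \sum_i\omega_i\bigl(T_f(r)-N^{[k]}_{(f,a_i)}(r)\bigr)\le(k+1+\tilde\omega\eps)T_f(r)+S(r).$$
Since $\omega_i\le\tilde\omega$ and $\sum_i\omega_i-k-1=\tilde\omega(q-2n+k-1)$, this proves (a). Assertion (b) follows from $N^{[k]}\le kN^{[1]}$.
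\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply (a) with $\eps=1/j$. Choose increasing radii $r_j\to\infty$ such that, beyond $r_j$, the exceptional set has measure at most $2^{-j}$ and the error term is at most $T_f(r)/j$. Use the $j$-th inequality on $[r_j,r_{j+1})$.
\end{proof}

\noindent{\bf Examples.} These justify Remark 2. The hyperplanes are fixed, and $z$ is one coordinate of $\C^m$.

1) Let $a_1,\dots,a_q$ be any hyperplanes in general position, with $q\ge2n-k+2$. Let $v$ span the common kernel of $a_1,\dots,a_n$. Let $v_0,\dots,v_{k-1}$ be a basis of the common kernel of $a_{n+1},\dots,a_{2n-k+1}$. Put $f=e^zv+\sum_{l<k}z^lv_l$. By general position, $f$ has rank $k+1$ and no $(f,a_i)$ vanishes identically. For $i\le2n-k+1$, the function $(f,a_i)$ is a polynomial or a multiple of $e^z$. Hence
$$\sum_iN_{(f,a_i)}(r)\le(q-2n+k-1)T_f(r)+o(T_f(r)).$$
So the coefficient in (a) is optimal, even without truncation. For $k=1$ this also covers (b).

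2) Let $f=(1:e^z:\dots:e^{kz}:0:\dots:0)$. Choose $a_i$ with $(f,a_i)=(e^z-c_i)^k$, where the $c_i$ are distinct positive numbers. If their last $n-k$ coefficients are generic, the $a_i$ are in general position. For $l\le k$ we have $N^{[l]}_{(f,a_i)}(r)=(l/k+o(1))T_f(r)$. So (a) fails at level $k-1$ when $q>k(2n-k+1)$, and the slope $1/k$ in (b) is optimal.

For $k=n$, take the $n+1$ coordinate hyperplanes together with $q-n-1$ of these $a_i$. They are in general position, because generalized Vandermonde determinants in distinct positive numbers do not vanish. The sum of their counting functions at level $1$ is $\bigl(\frac{q-n-1}n+o(1)\bigr)T_f(r)$. So (b) is optimal for $k=n$.

\begin{thebibliography}{99}
\bibitem{Br} R. Brody, {\it Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. {\bf 235} (1978), 213--219.

\bibitem{Ca} H. Cartan, {\it Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees}, Mathematica (Cluj) {\bf 7} (1933), 5--31.

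\bibitem{DT} G. Dethloff and T. V. Tan, {\it A second main theorem for moving hypersurface targets}, Houston J. Math. {\bf 37} (2011), 79--111.

\bibitem{ES} A. Eremenko and M. Sodin, {\it The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory}, St. Petersburg Math. J. {\bf 3} (1992), 109--136.

\bibitem{FW} G. Faltings and G. W\"ustholz, {\it Diophantine approximations on projective spaces}, Invent. Math. {\bf 116} (1994), 109--138.

\bibitem{Fu} H. Fujimoto, {\it Value Distribution Theory of the Gauss Map of Minimal Surfaces in $\mathbf R^m$}, Vieweg, 1993.

\bibitem{Lo} L. Lov\'asz, {\it Submodular functions and convexity}, in: Mathematical Programming: The State of the Art, Springer, 1983, 235--257.

\bibitem{Nc} E. I. Nochka, {\it On the theory of meromorphic functions}, Soviet Math. Dokl. {\bf 27} (1983), 377--381.

\bibitem{NW} J. Noguchi and J. Winkelmann, {\it Nevanlinna Theory in Several Complex Variables and Diophantine Approximation}, Springer, 2014.

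\bibitem{Os} C. F. Osgood, {\it Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory {\bf 21} (1985), 347--389.

\bibitem{PNN} Pham Duc Thoan, Nguyen Hai Nam and Nguyen Van An, {\it Second main theorems with weighted counting functions and its applications}, arXiv:1902.04461.

\bibitem{Q16} S. D. Quang, {\it Second main theorems for meromorphic mappings intersecting moving hyperplanes with truncated counting functions and unicity problem}, Abh. Math. Semin. Univ. Hambg. {\bf 86} (2016), 1--18.

\bibitem{Q19} S. D. Quang, {\it Second main theorems for meromorphic mappings and moving hyperplanes with truncated counting functions}, Proc. Amer. Math. Soc. {\bf 147} (2019), 1657--1669; arXiv:1806.01647.

\bibitem{QC} S. D. Quang and N. L. Chi, {\it Meromorphic mappings into projective varieties intersecting arbitrary families of moving hypersurfaces}, arXiv:2605.26034.

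\bibitem{Ru} M. Ru, {\it A uniqueness theorem with moving targets without counting multiplicity}, Proc. Amer. Math. Soc. {\bf 129} (2001), 2701--2707.

\bibitem{RS} M. Ru and W. Stoll, {\it The Cartan conjecture for moving targets}, Proc. Sympos. Pure Math. {\bf 52}, Part 2 (1991), 477--508.

\bibitem{RW} M. Ru and J. T.-Y. Wang, {\it Truncated second main theorem with moving targets}, Trans. Amer. Math. Soc. {\bf 356} (2004), 557--571.

\bibitem{Sh} M. Shirosaki, {\it Another proof of the defect relation for moving targets}, T\^ohoku Math. J. {\bf 43} (1991), 355--360.

\bibitem{St} N. Steinmetz, {\it Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. {\bf 368} (1986), 134--141.

\bibitem{TQ} D. D. Thai and S. D. Quang, {\it Second main theorem with truncated counting function in several complex variables for moving targets}, Forum Math. {\bf 20} (2008), 163--179.

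\bibitem{Vo} P. Vojta, {\it On the Nochka--Chen--Ru--Wong proof of Cartan's conjecture}, J. Number Theory {\bf 125} (2007), 229--234.

\bibitem{Ya} K. Yamanoi, {\it The second main theorem for small functions and related problems}, Acta Math. {\bf 192} (2004), 225--294.
\end{thebibliography}

\end{document}
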